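\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Zeros and integrability of Bergman kernels of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_\Om$ and $P_\Om$ denote the Bergman kernel and the Bergman projection of a bounded convex domain $\Om\subset\C^n$. We prove that the kernel of
$$
\{z\in\C^2:\ |z_1|<1,\ |z_2|<1,\ |z_1|+|z_2|<2-\e\}
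$$
has zeros for all small $\e>0$. This answers the question of Boas on the Lu Qi-Keng property of convex domains in $\C^2$. In fact, the kernel of a generic convex domain has zeros in every dimension $n\ge2$. We also show that $K_\Om(\cdot,w)$ may be unbounded when $n=2$, and that it may lie outside $L^p(\Om)$ as soon as $1-\frac2p\ge\frac4{\sqrt n}$. As a consequence, for each $p\ne2$ there is a smoothly bounded convex domain on which $P_\Om$ is not bounded on $L^p$. The proofs rest on the moments of model domains with a translation or a dilation symmetry.
\end{abstract}

\maketitle

\section{Introduction and previous results}

For a domain $\Om\subset\C^n$ and $1\le p<\infty$, let $A^p(\Om)$ be the space of holomorphic functions in $L^p(\Om)$, taken with respect to the Lebesgue measure $dV$. The orthogonal projection of $L^2(\Om)$ onto $A^2(\Om)$ is the Bergman projection
$$
P_\Om(f)(z)=\int_\Om K_\Om(z,w)f(w)\,dV(w),\quad z\in\Om,
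$$
and $K_\Om$ is the Bergman kernel. We write $\|P_\Om\|_p$ for the least constant, possibly infinite, such that $\|P_\Om(f)\|_{L^p}\le\|P_\Om\|_p\|f\|_{L^p}$ for all $f\in L^2\cap L^p$. Since $P_\Om$ is self-adjoint, $\|P_\Om\|_p=\|P_\Om\|_{p'}$ for $1<p<\infty$. A domain whose kernel does not vanish on $\Om\times\Om$ is called a Lu Qi-Keng domain.

If $\Om$ is a bounded convex domain in the plane, then its Riemann map onto the disc has a bounded and non-vanishing derivative. Hence each function $K_\Om(\cdot,w)$ is zero-free and bounded. We will show that both properties fail for convex domains in $\C^2$.

Our starting point is the work of Pel\'aez, de la Rosa and R\"atty\"a \cite{PRR} on the projection $P_\om$ induced by a radial weight $\om$ on the disc. There the kernel is the generating function of the reciprocals of the moments $\om_{2k+1}$, where $\om_x=\int_0^1r^x\om(r)\,dr$, and $P_\om$ maps $z^k\varphi(|z|)$ to a multiple of $z^k$. This yields the moment condition
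\begin{equation}\label{eq:Dp}
D_p(\om,\nu)=\sup_{k\ge0}\frac{(\nu_{kp+1})^{\frac1p}(\sigma_{kp'+1})^{\frac1{p'}}}{\om_{2k+1}}
\le\|P_\om\|_{L^p_\nu\to L^p_\nu},\quad \sigma=\om^{p'}\nu^{-\frac{p'}p},
\end{equation}
which extends a condition of Dostani\'c \cite{Dos}. Questions on $P_\om$ then become questions on moments; see \cite{LW} for recent progress in this direction. We use the same principle with dilations and translations in place of rotations. The moments are now analytic functions of a continuous parameter, and it is their zeros that matter.

Consider first, for $n\ge2$ and $0<\theta<\frac\pi2$, the bounded convex domain
$$
\Gamma_{n,\theta}=\left\{(s,z')\in\C\times\C^{n-1}:\ 0<|s|<1,\ |\arg s|<\theta,\ |z'|<\Re s\right\}
$$
and its moment function
$$
M_{n,\theta}(x)=\int_{-\theta}^\theta e^{ixt}\cos^{2n-2}t\,dt,\quad x\in\R,
$$
which is real and even. If the monomials are formally replaced by the homogeneous functions $s^{-2n/p}$ and $s^{-2n/p'}$, then the quotient in \eqref{eq:Dp} turns into $M_{n,\theta}(0)/|M_{n,\theta}(2n(1-\frac2p))|$. This suggests the following necessary condition for the integrability of the kernel.

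\begin{proposition}\label{pr:moment}
Let $n\ge2$, $0<\theta<\frac\pi2$ and $\Gamma=\Gamma_{n,\theta}$, and assume that $M_{n,\theta}(x)=0$ for some $0<x<2n$. Then there exists a holomorphic function $G\not\equiv0$ on $\Gamma$ such that
$$
K_\Gamma(\cdot,w)\notin L^p(\Gamma)\quad\text{whenever}\quad G(w)\ne0\quad\text{and}\quad 1-\frac2p>\frac{x}{2n}.
$$
\end{proposition}

Let us recall what is known about convex domains. The projection is bounded on $L^p$ for all $1<p<\infty$ if the boundary is smooth and of finite type \cite{MS}, and it preserves $C^\infty(\overline\Om)$ whenever the boundary is smooth \cite{BS}. On the Lie ball in $\C^n$, $n\ge3$, it is bounded on $L^p$ exactly when $\max\{p,p'\}<\frac{3n-2}{n-2}$ \cite{BB,BN}. This range contains $[\frac32,3]$ in every dimension, and the functions $K_\Om(\cdot,w)$ of the Lie ball are bounded. Kernels outside $L^p$ are known on various non-convex domains, see \cite{Zey} and the recent paper \cite{BGN}. For an arbitrary convex domain there is the following result of Chen. It is contained in \cite[Theorem~1.1]{Chen}, because the hyperconvexity index of such a domain is at least one.

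\begin{lettertheorem}\label{th:A}
Let $\Om\subset\C^n$ be a bounded convex domain and $w\in\Om$. Then $K_\Om(\cdot,w)\in L^p(\Om)$ for all $2\le p<2+\frac2{2n-1}$.
\end{lettertheorem}

Our first main result shows that the upper limit for $p$ in Theorem~\ref{th:A} must be finite for $n=2$, and must tend to $2$ as $n\to\infty$.

\begin{theorem}\label{th:integrability}
\begin{itemize}
\item[\rm(i)] There exist a bounded convex domain $\Om\subset\C^2$, a point $w\in\Om$ and $p_0<\infty$ such that $K_\Om(\cdot,w)\notin L^p(\Om)$ for all $p>p_0$.
\item[\rm(ii)] For each $n\ge17$ there exist a bounded convex domain $\Om\subset\C^n$ and a point $w\in\Om$ such that $K_\Om(\cdot,w)\notin L^p(\Om)$ whenever $1-\frac2p\ge\frac4{\sqrt n}$.
\end{itemize}
For these domains and exponents $\|P_\Om\|_p=\infty$, and there is a $\overline\partial$-closed $(0,1)$-form with coefficients in $C^\infty_c(\Om)$ whose canonical solution does not belong to $L^p(\Om)$.
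\end{theorem}

Theorems~\ref{th:A} and~\ref{th:integrability} place the worst integrability exponent for convex domains in $\C^n$ between $2+\frac2{2n-1}$ and $2+O(n^{-1/2})$. We have not been able to close this gap.

On smooth convex domains the functions $K_\Om(\cdot,w)$ are bounded by \cite{BS}. Nevertheless, the range of boundedness of the projection collapses at least at the same rate.

\begin{theorem}\label{th:smooth}
For each $n\ge17$ there exists a bounded convex domain $\Om\subset\C^n$ with $C^\infty$ boundary such that $\|P_\Om\|_p=\infty$ whenever $\big|1-\frac2p\big|\ge\frac4{\sqrt n}$. In particular, $p=2$ is the only exponent for which the Bergman projection is bounded on $L^p$ on all smoothly bounded convex domains.
\end{theorem}

That zeros of the Fourier--Laplace transform of a weight produce singular terms in a Bergman kernel was discovered by Kiselman \cite{Kis} and Barrett \cite{Bar} for the worm domains. The function $G$ in Proposition~\ref{pr:moment} is modelled on the dual singular functions of elliptic problems at a corner \cite{Gri}. In Theorem~\ref{th:smooth} we use the decomposition of the Bergman space of a Hartogs domain \cite{Lig}, which Zeytuncu \cite{ZeyT} applied to $L^p$ problems.

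We now turn to zeros. Boas \cite{Boas96} proved that the kernel of a generic domain of holomorphy has zeros. Convex examples were found by Boas, Fu and Straube \cite{BFS}.

\begin{lettertheorem}\label{th:B}
The domain $\{z\in\C^n:|z_1|+\dots+|z_n|<1\}$ is not a Lu Qi-Keng domain if $n\ge3$.
\end{lettertheorem}

Further convex examples, all in dimension at least three, are given in \cite{Ng,PY}. For $n=2$ the kernel of the domain in Theorem~\ref{th:B} vanishes only at the boundary \cite{BFS}. Boas \cite{Boas00} asked for a bounded convex domain in $\C^2$ whose kernel has zeros in the interior. As far as we know, this problem has remained open. Our last main result solves it, even within the class of Reinhardt domains.

\begin{theorem}\label{th:zeros}
\begin{itemize}
\item[\rm(i)] For all sufficiently small $\e>0$, the convex domain
$$
\Om_\e=\{z\in\C^2:\ |z_1|<1,\ |z_2|<1,\ |z_1|+|z_2|<2-\e\}
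$$
is not a Lu Qi-Keng domain.
\item[\rm(ii)] There exists a bounded, strongly convex, complete Reinhardt domain in $\C^2$ with real-algebraic boundary which is not a Lu Qi-Keng domain.
\item[\rm(iii)] Let $n\ge2$, and equip the set of bounded convex domains in $\C^n$ with the Hausdorff metric. Then the domains whose Bergman kernel has zeros form an open and dense subset.
\end{itemize}
\end{theorem}

The proof expands the kernel of a tube domain by means of its reciprocal moments. Near one face of the tube the kernel has a double pole whose coefficient is exponentially smaller than the regular part, and this forces a zero. The passage from the tube to bounded domains uses the theorems of Ramadanov and Hurwitz, as in \cite{Boas96,BFS}.

Section~\ref{s2} contains the proof of Proposition~\ref{pr:moment} and a comparison between the projections of convex domains with and without smooth boundary. Theorems~\ref{th:integrability} and~\ref{th:smooth} are deduced in Section~\ref{s3}, and Section~\ref{s4} deals with Theorem~\ref{th:zeros}. Theorems~\ref{th:A} and~\ref{th:B} are not used in the proofs.

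Throughout, $\langle f,g\rangle=\int f\overline g\,dV$. Both $a\lesssim b$ and $a=O(b)$ mean that $|a|\le Cb$, with $C$ independent of the variables that are allowed to change.

\section{Necessary conditions}\label{s2}

We will use the following standard fact several times.

\begin{lemma}\label{le:dense}
Let $\Om\subset\C^n$ be a bounded convex domain and $1\le q<\infty$. Then the holomorphic polynomials are dense in $A^q(\Om)$.
\end{lemma}

\begin{proof}
We may assume that $0\in\Om$. If $F\in A^q(\Om)$, then $F(tz)\to F(z)$ in $L^q(\Om)$ as $t\to1^-$. Each $F(t\,\cdot)$ is holomorphic near the compact convex set $\overline\Om$, so by the Oka--Weil theorem it is a uniform limit of polynomials there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:moment}]
Let $S=\{s=re^{it}:0<r<1,\ |t|<\theta\}$, and put $N=2n-2$ and $a=-n-\frac x2$. The fibre of $\Gamma$ over $s\in S$ is a ball centred at the origin, of volume $c_n(\Re s)^N$. Therefore the function $s^a$ belongs to $L^q(\Gamma)$ if and only if $aq+2n>0$, that is,
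\begin{equation}\label{eq:sa}
s^a\in L^q(\Gamma)\quad\Longleftrightarrow\quad \frac2q-1>\frac x{2n}.
\end{equation}
In particular, $s^a\in L^1(\Gamma)\setminus L^2(\Gamma)$.

Set $c=a+2n-1$ and
$$
U(s)=2i\,\overline s^{\,c}\int_{-\theta}^te^{-ixy}\cos^Ny\,dy,\quad s=re^{it}\in S.
$$
Since $\partial\overline s/\partial s=0$, $\partial t/\partial s=1/(2is)$ and $-(c+1)-x=a$, we have
$$
\frac{\partial U}{\partial s}=r^{c-1}e^{-i(c+1)t}e^{-ixt}\cos^Nt=s^a(\Re s)^N.
$$
Clearly $U$ vanishes on the side $t=-\theta$. It vanishes on the side $t=\theta$ as well, because $M_{n,\theta}(-x)=0$.

Let $\chi=\chi(r)$ be a smooth function which equals $1$ near $r=0$ and $0$ near $r=1$, and define
$$
f(s,z')=\frac1{(\Re s)^N}\frac{\partial}{\partial s}\big((1-\chi)U\big)(s).
$$
This function vanishes near $s=0$, and $\Re s\ge r\cos\theta$ on $S$. Thus $f$ is bounded on $\Gamma$. If $F$ is a holomorphic polynomial, then the mean value property in $z'$ gives
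\begin{equation}\label{eq:stokes}
\langle s^a-f,F\rangle
=c_n\int_S\frac{\partial}{\partial s}\Big(\chi(r)U(s)\overline{F(s,0)}\Big)\,dV(s)=0.
\end{equation}
To see the last identity, apply Stokes' theorem on $S\cap\{r>\delta\}$. The only boundary term comes from the arc $r=\delta$, and it is $O(\delta^{c+1})$, where $c+1=n-\frac x2>0$.

Now let $G=s^a-P_\Gamma(f)$. This function is holomorphic on $\Gamma$, and $G\not\equiv0$ because $s^a\notin L^2(\Gamma)$. By \eqref{eq:stokes}, $\langle G,F\rangle=0$ for every holomorphic polynomial $F$.

Let $p$ satisfy $1-\frac2p>\frac x{2n}$. As $\frac2{p'}-1=1-\frac2p$ and $p'<2$, we have $G\in A^{p'}(\Gamma)$ by \eqref{eq:sa}. Assume that $K_\Gamma(\cdot,w)\in L^p(\Gamma)$. Approximating $K_\Gamma(\cdot,w)$ by polynomials in $A^p(\Gamma)$, we obtain $\langle G,K_\Gamma(\cdot,w)\rangle=0$. On the other hand, the identity $\langle F,K_\Gamma(\cdot,w)\rangle=F(w)$ holds for polynomials, and both of its sides are continuous on $A^{p'}(\Gamma)$. By Lemma~\ref{le:dense} it holds for $F=G$. Hence $G(w)=0$, as required.
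\end{proof}

The next result shows that one additional variable suffices to make the boundary smooth. Testing on powers of that variable leads to a one-weight inequality of the kind studied in \cite{PRR}.

\begin{proposition}\label{pr:smoothing}
Let $n\ge2$ and let $D\subset\C^{n-1}$ be a bounded convex domain. Then there exists a bounded convex domain $\Om\subset\C^n$ with $C^\infty$ boundary such that $\|P_D\|_p\le\|P_\Om\|_p$ for all $1<p<\infty$.
\end{proposition}

\begin{proof}
We may assume that $0\in D$. Let $h$ be the support function of $D$ on the unit sphere $\Sigma$ of $\R^{2n-2}$. Choose $\phi\in C^\infty(\R)$ such that $\phi=0$ on $(-\infty,0]$, $\phi''>0$ on $(0,1)$ and $\phi''=0$ on $[1,\infty)$, and set
$$
\psi(w)=\int_\Sigma\phi\big(w\cdot v-h(v)\big)\,dv,\quad w\in\C^{n-1}.
$$
Then $\psi$ is smooth, convex and non-negative, its zero set is $\overline D$, and its derivatives of each positive order are bounded. Moreover, $\psi(w)\lesssim|w|$, and $\psi(w)\ge c|w|$ for some $c>0$ and all large $|w|$. The series
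$$
\rho(z')=\sum_{i=1}^\infty2^{-i^2}\psi(2^iz')
$$
thus defines a smooth convex function, with $\rho(0)=0$, which tends to infinity as $|z'|\to\infty$. It follows that
$$
\Om=\{(z',z_n)\in\C^{n-1}\times\C:\ \rho(z')+|z_n|^2<1\}
$$
is a bounded convex domain with $C^\infty$ boundary.

Fix $p$ with $\|P_\Om\|_p<\infty$. For $j\in\N$ put
$$
k_j=2^{j^2+j},\quad R_j(w)=\max\{1-\rho(2^{-j}w),0\},\quad
\om_j=R_j^{k_j+1},\quad \nu_j=R_j^{\frac{pk_j}2+1}.
$$
If $w\in\overline D$, then the terms of $\rho(2^{-j}w)$ with $i\le j$ vanish, and so
$$
k_j\rho(2^{-j}w)\lesssim k_j\sum_{i>j}2^{-i^2+i-j}\lesssim2^{-j}.
$$
For arbitrary $w$, the term with $i=j$ gives $k_j\rho(2^{-j}w)\ge2^j\psi(w)$. Consequently,
\begin{equation}\label{eq:weights}
\om_j\to1\ \text{ and }\ \nu_j\to1\ \text{ uniformly on }\overline D,\qquad
\om_j\le e^{-2^j\psi}\ \text{ on }\C^{n-1}.
\end{equation}

Let $f\in C_c(D)$ and let $j$ be large. Since $P_\Om$ commutes with the rotations of $z_n$, it maps $z_n^{k_j}f(2^jz')$ to a function of the form $z_n^{k_j}F_j(2^jz')$. Integration in $z_n$ shows that $F_j$ is the orthogonal projection of $f$ onto the holomorphic functions in $L^2(\om_j\,dV)$ on $\{R_j>0\}$, and also that
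\begin{equation}\label{eq:oneweight}
\int|F_j|^p\nu_j\,dV\le\|P_\Om\|_p^p\int|f|^p\nu_j\,dV.
\end{equation}
Since $\int|F_j|^2\om_j\,dV\le\|f\|_{L^2}^2$, a subsequence of $\{F_j\}$ converges to some $F\in A^2(D)$, both locally uniformly on $D$ and weakly in $L^2(D)$.

Let $Q$ be a holomorphic polynomial. Then $\int(f-F_j)\overline Q\,\om_j\,dV=0$. By the Cauchy--Schwarz inequality, the contribution of $\C^{n-1}\setminus D$ to this integral is at most
$$
\|f\|_{L^2}\left(\int_{\C^{n-1}\setminus\overline D}|Q|^2e^{-2^j\psi}\,dV\right)^{\frac12},
$$
which tends to zero by dominated convergence. Together with \eqref{eq:weights} this gives $\int_D(f-F)\overline Q\,dV=0$, and hence $F=P_D(f)$ by Lemma~\ref{le:dense}. Fatou's lemma and \eqref{eq:oneweight} now yield $\|P_D(f)\|_{L^p}\le\|P_\Om\|_p\|f\|_{L^p}$. The assertion follows because $C_c(D)$ is dense in $L^2\cap L^p$.
\end{proof}

\section{Main results on integrability}\label{s3}

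It remains to locate zeros of the moment function.

\begin{lemma}\label{le:zero}
\begin{itemize}
\item[\rm(i)] If $\frac\pi3<\theta<\frac\pi2$, then $M_{2,\theta}$ has a zero in $(0,4)$.
\item[\rm(ii)] If $n\ge2$ and $\theta=(2n-2)^{-1/2}$, then $M_{n,\theta}$ has a zero $x>0$ with $\frac x{2n}<\frac{10}{3\sqrt n}$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $M_{n,\theta}$ is real and $M_{n,\theta}(0)>0$, it is enough to find a suitable point at which it is negative.

(i) A direct integration gives
\begin{equation*}
\begin{split}
M_{2,\theta}(4)&=\frac{3\sin2\theta+3\sin4\theta+\sin6\theta}{12}\\
&=\frac16\sin2\theta\,(1+\cos2\theta)(1+2\cos2\theta),
\end{split}
\end{equation*}
which is negative for $\frac\pi3<\theta<\frac\pi2$.

(ii) For $0<t<\theta$ we have
$$
1>\cos^{2n-2}t\ge\left(1-\frac{t^2}2\right)^{2n-2}\ge1-(n-1)t^2>\frac12.
$$
Let $x_1=\frac{3\pi}{2\theta}$. Then $\cos(x_1t)$ is positive on $(0,\frac\theta3)$ and negative on $(\frac\theta3,\theta)$, and therefore
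$$
\frac12M_{n,\theta}(x_1)<\int_0^{\theta/3}\cos(x_1t)\,dt+\frac12\int_{\theta/3}^\theta\cos(x_1t)\,dt=\frac1{x_1}-\frac1{x_1}=0.
$$
Finally, $\frac{x_1}{2n}<\frac{3\pi}{2\sqrt{2n}}<\frac{10}{3\sqrt n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:integrability}]
For (i), take $\Om=\Gamma_{2,\theta}$ with $\frac\pi3<\theta<\frac\pi2$, and let $x$ be the zero given by Lemma~\ref{le:zero}(i). By Proposition~\ref{pr:moment} the assertion holds with $p_0=\frac8{4-x}$.

If $n\ge12$, then $\frac{10}{3\sqrt n}<1$, so Proposition~\ref{pr:moment} applies to the zero given by Lemma~\ref{le:zero}(ii). Thus $\Gamma_n=\Gamma_{n,(2n-2)^{-1/2}}$ contains a point $w$ such that
\begin{equation}\label{eq:range}
K_{\Gamma_n}(\cdot,w)\notin L^p(\Gamma_n)\quad\text{whenever}\quad1-\frac2p\ge\frac{10}{3\sqrt n}.
\end{equation}
This proves (ii).

Let now $\Om$ be any bounded domain with $K_\Om(\cdot,w)\notin L^p(\Om)$. Choose $v\in C_c^\infty(\Om)$ radial about $w$, supported in a small ball and of integral one. The mean value property gives $P_\Om(v)=K_\Om(\cdot,w)$, and hence $\|P_\Om\|_p=\infty$. The canonical solution of $\overline\partial u=\overline\partial v$ is $v-P_\Om(v)$, which does not belong to $L^p(\Om)$.
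\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:smooth}]
Let $n\ge17$, and let $\Om$ be the domain that Proposition~\ref{pr:smoothing} associates with $D=\Gamma_{n-1}$. Since $\frac{10}{3\sqrt{n-1}}\le\frac4{\sqrt n}$, it follows from \eqref{eq:range} and the last paragraph of the preceding proof that $\|P_\Om\|_p\ge\|P_D\|_p=\infty$ whenever $1-\frac2p\ge\frac4{\sqrt n}$. The exponents $p<2$ are obtained by duality.
\end{proof}

\section{Proof of Theorem~\ref{th:zeros}}\label{s4}

The model in this section is the tube
$$
T=\{w\in\C^2:\ \Re w_1>0,\ \Re w_2>0,\ \Re w_1+\Re w_2>1\}.
$$
In the first three steps we show that $K_T$ has zeros. In the last two we carry these zeros over to bounded domains.

\medskip

\noindent{\bf Step 1. The kernel in terms of moments.} Let $B=T\cap\R^2$ and $L(\xi)=\int_Be^{-y\cdot\xi}\,dy$. This moment is finite exactly for $\xi\in(0,\infty)^2$. By the Paley--Wiener theorem for Bergman spaces on tubes (see \cite{Sai}), $A^2(T)$ consists of the functions $\int_{(0,\infty)^2}\varphi(\xi)e^{-w\cdot\xi}\,d\xi$ for which the squared norm $(2\pi)^2\int|\varphi(\xi)|^2L(2\xi)\,d\xi$ is finite. Hence
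$$
K_T(w,w')=\frac1{16\pi^2}\int_{(0,\infty)^2}\frac{e^{-s\cdot\xi}}{L(\xi)}\,d\xi,\quad s=\frac{w+\overline{w'}}2.
$$
Every $s\in T$ occurs here, as is seen by taking $w=s$ and $w'=\overline s$.

Write $\xi=(\tau+\eta,\tau-\eta)$ with $\tau>|\eta|$. In the variables $y_1+y_2$ and $y_1-y_2$ we find
$$
L(\xi)=\frac1\eta\int_1^\infty e^{-t\tau}\sinh(t\eta)\,dt
=\frac{e^{-\tau}\,(\tau+\gamma(\eta))}{g(\eta)(\tau^2-\eta^2)},
$$
where
$$
g(\eta)=\frac\eta{\sinh\eta},\qquad\gamma(\eta)=\eta\coth\eta.
$$
Put $u=s_1+s_2-1$ and $v=s_1-s_2$. Then $s\in T$ if and only if $\Re u>0$ and $|\Re v|<1+\Re u$. Further, $8\pi^2K_T(w,w')=k(u,v)$, where
\begin{equation}\label{eq:k}
k(u,v)=\int_\R e^{-v\eta}J(u,\eta)\,d\eta,\quad
J(u,\eta)=g(\eta)\int_{|\eta|}^\infty e^{-u\tau}\frac{\tau^2-\eta^2}{\tau+\gamma(\eta)}\,d\tau.
\end{equation}
It therefore suffices to find a zero of $k$ with $\Re u>0$ and $\Re v=\frac12$.

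\medskip

\noindent{\bf Step 2. Expansion near the face $\Re u=0$.} Let $\Re u>0$ and $|u|\le1$. Since $\gamma^2-\eta^2=g^2$, we have
$$
\frac{\tau^2-\eta^2}{\tau+\gamma}=\tau-\gamma+\frac{g^2}{\tau+\gamma}.
$$
Writing $\int_{|\eta|}^\infty=\int_0^\infty-\int_0^{|\eta|}$ in \eqref{eq:k}, we obtain
$$
J(u,\eta)=\frac g{u^2}-\frac{g\gamma}u+g^3E(u\gamma)+g\int_0^{|\eta|}e^{-u\tau}\frac{\eta^2-\tau^2}{\tau+\gamma}\,d\tau,
$$
where $E(z)=\int_0^\infty\frac{e^{-zt}}{1+t}\,dt$. If $c_0$ denotes Euler's constant, then
$$
E(z)=-\log z-c_0+O(|z|^{1/2}),\quad\Re z>0.
$$
For $|z|\le1$ this follows from the expansion of the exponential integral, and for $|z|\ge1$ from the bound $|E(z)|\le2/|z|$.

Observe also that $|e^{-u\tau}-1|\le|u|\tau$, $1\le\gamma(\eta)\le1+|\eta|$ and $g(\eta)\lesssim(1+|\eta|)e^{-|\eta|}$. It follows that
$$
J(u,\eta)=\frac g{u^2}-\frac{g\gamma}u-g^3\log u+R(\eta)-g^3(\log\gamma+c_0)
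+O\left(|u|^{\frac12}e^{-\frac34|\eta|}\right),
$$
where
$$
R(\eta)=g(\eta)|\eta|^3\int_0^1\frac{1-t^2}{t|\eta|+\gamma(\eta)}\,dt.
$$
Write $\widetilde h(v)=\int_\R e^{-v\eta}h(\eta)\,d\eta$. Then, uniformly on the line $\Re v=\frac12$,
\begin{equation}\label{eq:expansion}
k(u,v)=\frac{A_1(v)}{u^2}-\frac{A_2(v)}u-A_3(v)\log u+A_4(v)+O(|u|^{\frac12}),
\end{equation}
where $A_j=\widetilde{h_j}$ and
$$
h_1=g,\quad h_2=g\gamma,\quad h_3=g^3,\quad h_4=R-g^3(\log\gamma+c_0).
$$

\medskip

\noindent{\bf Step 3. The kernel $K_T$ has zeros.} Let $v=\frac12+iy$ and $y\to\infty$. The first coefficient is a classical integral:
\begin{equation}\label{eq:A1}
A_1(v)=\frac{\pi^2}{2\cos^2\frac{\pi v}2}=2\pi^2i\,e^{-\pi y}(1+o(1)).
\end{equation}
The functions $h_2$ and $h_3$ are holomorphic for $|\Im\eta|<\pi$, and they are $O(e^{-\frac34|\Re\eta|})$ for $|\Im\eta|\le3$. Moving the path of integration to $\Im\eta=-3$ gives
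\begin{equation}\label{eq:A23}
A_2(v)=O(e^{-3y}),\qquad A_3(v)=O(e^{-3y}).
\end{equation}

The function $g^3(\log\gamma+c_0)$ is smooth on $\R$, and each of its derivatives is $O(e^{-|\eta|})$. Hence it contributes $O(y^{-5})$ to $A_4(v)$. The function $R$ is even, and its restriction to $[0,\infty)$ is smooth up to the origin, with each derivative $O(e^{-\frac34\eta})$. Moreover, $R(\eta)=\frac23\eta^3+O(\eta^4)$ as $\eta\to0^+$. Five integrations by parts yield
$$
\int_0^\infty R(\eta)e^{\pm v\eta}\,d\eta=\frac4{v^4}+O(y^{-5}),
$$
and therefore
\begin{equation}\label{eq:A4}
A_4(v)=\frac8{y^4}(1+o(1)).
\end{equation}

Now set
$$
u_y=\frac\pi2\,y^2e^{-\frac{\pi y}2}e^{-\frac{i\pi}4},
$$
so that $A_1(v)/u_y^2=-8y^{-4}(1+o(1))$ by \eqref{eq:A1}. Let $u=\lambda u_y$ with $|\lambda-1|\le\frac12$. Then $|\arg u|\le\frac\pi4+\frac\pi6<\frac\pi2$, and thus \eqref{eq:expansion} applies for large $y$. By \eqref{eq:A23} and the inequality $\frac\pi2<3$, its second, third and last terms are exponentially small in $y$. In view of \eqref{eq:A4} we conclude that
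$$
\lim_{y\to\infty}\frac{y^4}8\,k\Big(\lambda u_y,\frac12+iy\Big)=1-\frac1{\lambda^2}
$$
uniformly for $|\lambda-1|\le\frac12$. The functions on the left are holomorphic in $\lambda$, and the limit has a simple zero at $\lambda=1$. By Hurwitz's theorem they have zeros for all large $y$. Hence $T$ is not a Lu Qi-Keng domain.

\medskip

\noindent{\bf Step 4. Passing to subdomains.} We say that domains $D_j$ \emph{exhaust} a domain $D$ if $D_j\subset D$ and each compact subset of $D$ is contained in $D_j$ for all large $j$. We will use the following form of Ramadanov's theorem \cite{Ram}:
\begin{equation}\label{eq:ram}\tag{$*$}
\parbox{0.82\textwidth}{If $D_j$ exhaust $D$, $K_D(w,w)>0$ on $D$ and $K_D$ has a zero, then $K_{D_j}$ has a zero for all large $j$.}
\end{equation}
For completeness we give the argument. Let $K_D(z,w)=0$, and extend $F_j=K_{D_j}(\cdot,w)$ by zero to $D$. The numbers $\|F_j\|_{L^2}^2=K_{D_j}(w,w)$ are bounded for large $j$, since $D_j$ contains a fixed ball centred at $w$. Every weak limit point $F$ of $\{F_j\}$ is holomorphic on $D$ and satisfies $\langle H,F\rangle=H(w)$ for all $H\in A^2(D)$. Thus $F_j\to K_D(\cdot,w)$ weakly, and hence locally uniformly. The limit vanishes at $z$ but not at $w$, so \eqref{eq:ram} follows from Hurwitz's theorem.

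The positivity assumption in \eqref{eq:ram} holds for all domains below, because they are biholomorphic to bounded ones. Note also that the existence of zeros is preserved by invertible complex affine maps.

\medskip

\noindent{\bf Step 5. Conclusion.} (i) Use the coordinates $w_j=(1-z_j)/\e$, $j=1,2$. Since $\Re z_j\le|z_j|$, the image of $\Om_\e$ is contained in $T$. Since $|1-\e w_j|=1-\e\Re w_j+O(\e^2)$ uniformly on compact sets, these images exhaust $T$ as $\e\to0^+$. Thus (i) follows from Step~3 and \eqref{eq:ram}.

\smallskip

(ii) Fix $\e$ as in (i). For $m\in\N$, the polynomial
$$
Q_m(z)=\frac1{2\pi}\int_0^{2\pi}|z_1+e^{it}z_2|^{2m}\,dt=\sum_{j=0}^m\binom mj^2|z_1|^{2j}|z_2|^{2m-2j}
$$
is convex. By the binomial theorem and the Cauchy--Schwarz inequality,
$$
Q_m(z)\le(|z_1|+|z_2|)^{2m}\le(m+1)Q_m(z).
$$
Hence the domains
$$
\left\{z\in\C^2:\ |z_1|^{2m}+|z_2|^{2m}+\frac{(m+1)Q_m(z)}{(2-\e)^{2m}}+\frac{|z|^2}m<1\right\}
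$$
exhaust $\Om_\e$. They are complete Reinhardt domains, and their defining polynomials have positive definite real Hessians. By \eqref{eq:ram} their kernels have zeros for all large $m$.

\smallskip

(iii) We first prove openness. Let $\Om$ be a bounded convex domain whose kernel has zeros, and assume that $0\in\Om$. If convex domains $D_j$ converge to $\Om$ in the Hausdorff metric, then their support functions converge uniformly on the unit sphere. So there are numbers $t_j\to1$ such that $t_jD_j$ exhaust $\Om$. By \eqref{eq:ram}, $K_{D_j}$ has zeros for all large $j$.

To prove density, let $\Om\subset\C^n$ be any bounded convex domain. After a translation we may assume that $\inf_\Om\Re\ell=0$ for some complex linear functional $\ell\ne0$. Let $\delta>0$ be small, and choose $a\in\Om$ with $\Re\ell(a)<\frac\delta2$. Next choose linearly independent complex linear functionals $\ell_1,\dots,\ell_n$ so close to $\ell$ that
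$$
\Re\ell_j(z-a)>\frac\delta4,\quad j=1,\dots,n,
$$
for all $z\in\Om$ with $\Re\ell(z)>\delta$. For $0<\e<\frac\delta4$ define
\begin{equation*}
\begin{split}
D_\e=\big\{z\in\Om:\ &\Re\ell_j(z-a)>0\ \text{ for } j=1,\dots,n,\\
&\Re(\ell_1+\ell_2)(z-a)>\e\big\}.
\end{split}
\end{equation*}
This is a convex domain which lies between $\Om\cap\{\Re\ell>\delta\}$ and $\Om$. It is therefore as close to $\Om$ as we wish if $\delta$ is small.

Since $a$ is an interior point of $\Om$, the images of $D_\e$ in the coordinates $w_j=\ell_j(z-a)/\e$ exhaust $T\times\{\zeta\in\C:\Re\zeta>0\}^{n-2}$ as $\e\to0^+$. The kernel of a product is the product of the kernels, so the kernel of this domain has zeros by Step~3. By \eqref{eq:ram} the same is true of $K_{D_\e}$ for all small $\e$, and the theorem is proved.\hfill$\Box$

\end{document}
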